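# Motivic decomposition of Lagrangian fibrations and the standard conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Corti–Hanamura motivic decomposition conjecture, and the relative Lefschetz standard conjecture modulo rational equivalence, for all projective Lagrangian fibrations and δ-regular weak abelian fibrations with smooth total space. The fibres may be reducible and non-reduced. We deduce Grothendieck's standard conjectures for every projective hyperkähler manifold with a Lagrangian fibration, whatever its deformation type.

## 1. Introduction

We work over $\mathbb C$, with rational coefficients. Let $f:X\to B$ be a projective morphism of quasi-projective varieties, with $X$ smooth of pure dimension $N$, not necessarily connected. The decomposition theorem [BBD] gives

$$Rf_*\mathbb Q_X[N]\cong\bigoplus_{i,Z}P^i_Z[-i],$$

where $P^i_Z$ is a semisimple perverse sheaf with strict support the irreducible closed set $Z$. An $f$-ample class $\eta$ induces isomorphisms $\eta^i:P^{-i}_Z\to P^i_Z$.

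Write $P^i=\bigoplus_ZP^i_Z$, $P_Z=\bigoplus_iP^i_Z$ and $P=\bigoplus_iP^i$. A relative correspondence $\alpha\in\mathcal C^k:=\mathrm{CH}_{N-k}(X\times_BX)$ induces an endomorphism $\bar\alpha$ of $P$ of degree $2k$, which preserves each $P_Z$.

The *motivic decomposition conjecture* of Corti and Hanamura [CH] says that such a decomposition comes from orthogonal idempotents in $\mathcal C^0$. The *relative Lefschetz standard conjecture* [ACLS] says that the inverses of the $\eta^i$ come from correspondences. When $B$ is a point, the latter is Grothendieck's Lefschetz standard conjecture, which over $\mathbb C$ implies the other standard conjectures for $X$.

### Previous results

Motivic decompositions were known in the following cases, among others:

- abelian schemes [DM, Kü] and semismall maps [dCM];
- families whose fibres are built from abelian varieties and Tate pieces [Wi, CDN];
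- compactified Jacobians of integral locally planar curves, and other dualizable abelian fibrations [MSY1];
- the $\mathrm{GL}_n$ Hitchin system [MSY2];
- a partial compactification of the universal abelian variety [BFIM].

For Lagrangian fibrations, the relative Lefschetz conjecture was known under a full support hypothesis [ACLS] and for the $\mathrm{GL}_n$ Hitchin system [MSY2]. Its version modulo rational equivalence was left open even in that case [MSY2, Remark 0.3(c)]. A sheaf-theoretic support theorem for Lagrangian fibrations is proved in [dCKS].

For projective hyperkähler manifolds, the standard conjectures are known in the deformation types $K3^{[n]}$ [CM], OG10 [HS] and generalized Kummer (by work of Foster and others; see [WW, Proposition 4.3]). For Lagrangian fibrations of arbitrary deformation type, Voisin [Vo2] proved the Lefschetz conjecture in degree 2, assuming the SYZ conjecture. Ancona, Cavicchi, Laterveer and Saccà [ACLS] proved it in all degrees under four assumptions: Picard rank two, SYZ, Ngô's hypotheses, and irreducibility of all fibres.

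### New results

For an irreducible closed set $Z\subset f(X)$, let $e(Z)$ be the dimension of the fibre over a general point of $Z$. Put

$$r(Z)=2e(Z)+\dim Z-N.$$

Thus $f$ is semismall exactly when $r(Z)\le0$ for all $Z$. A vector field is *vertical* if it annihilates functions pulled back from $B$.

**Definition 1.1.** The map $f$ is *semismall modulo flows* if the following holds for every such $Z$. There are a Zariski open $U\subset B$ meeting $Z$ and finitely many commuting vertical algebraic vector fields on $f^{-1}(U)$, whose values span a space of dimension at least $r(Z)$ at every point of $f^{-1}(Z\cap U)$.

**Proposition 1.2.** *The following maps are semismall modulo flows.*

*(a) Lagrangian fibrations. Here $X$ has dimension $2n$ and a closed nondegenerate algebraic 2-form, $f$ is surjective with all fibres of dimension $n$, and the general fibre is Lagrangian.*

*(b) δ-regular weak abelian fibrations [Ng]. Here $B$ is irreducible and the fibres have dimension $n=N-\dim B$. A smooth commutative $B$-group scheme of relative dimension $n$ acts on $X$ with affine stabilizers. Over a general point of any $Z$, its affine part has dimension at most $\operatorname{codim}Z$.*

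*Proof.* (a) We have $r(Z)=d:=\dim Z$. On an affine open set meeting $Z$, choose functions $t=(t_1,\dots,t_d)$ that are algebraically independent on $Z$. Since the general fibre is Lagrangian, the Hamiltonian fields of the $f^*t_j$ are vertical and commute. By generic smoothness, $t\circ f$ is smooth over a dense open $\Omega\subset\mathbb A^d$. The set $U=t^{-1}(\Omega)$ meets $Z$, and the $d$ fields are pointwise independent over $U$.

(b) Use a local frame of the Lie algebra of the group scheme. Over a general point of $Z$, all orbits have dimension at least $n-\operatorname{codim}Z=r(Z)$. ∎

**Theorem A.** *Let $f$ be semismall modulo flows.*

1. *Every $\alpha\in\mathcal C^0$ with $\bar\alpha=0$ is nilpotent.*
2. *The diagonal is a sum of orthogonal idempotents $\pi^i_Z\in\mathcal C^0$ such that $\bar\pi^i_Z$ is the projector onto $P^i_Z$. The relative Chow motives $h^i_Z=(X,\pi^i_Z)$ are unique up to isomorphism.*
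3. *For every $f$-ample $\eta$ and $i\ge0$, the map $\pi^i_Z\eta^i\pi^{-i}_Z:h^{-i}_Z\to h^i_Z(i)$ is an isomorphism of relative Chow motives.*
4. *Let $X'\to B$ also be semismall modulo flows. Suppose $B$ is covered by Zariski open sets $U$ such that $X_U$ and $X'_U$ are biholomorphic over $U$. Then $X$ and $X'$ have isomorphic Chow motives over $B$.*

**Theorem B.** *Every projective hyperkähler manifold admitting a Lagrangian fibration satisfies Grothendieck's standard conjectures.*

The SYZ conjecture, that a nonzero nef isotropic line bundle on a hyperkähler manifold is semiample, is proved in the recent preprints [EM, OAI]. Only the following corollary depends on them.

**Corollary C.** *Every projective hyperkähler manifold of Picard rank at least 5 satisfies the standard conjectures.*

### Method

The strategy comes from Wildeshaus [Wi]. He shows that being semisimple modulo nilpotents glues along a stratification, so that projectors can be lifted without formulas. In his theory the contribution of a stratum is controlled by the weight-zero part of $i^!M\to i^*M$ [Wi, Summary 2.12], a motivic version of the intersection form of [dCM]. The required finiteness comes from a description of the fibres in terms of abelian varieties.

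For an arbitrary singular Lagrangian fibre we have no such description. Our observation is that *only the intersection form has to factor through abelian varieties*. It is a cycle of dimension $r(Z)$, and we make it invariant under the flows. Its components are then single orbits, hence abelian varieties.

The use of Hamiltonian flows goes back to Ngô; see [AF]. Theorem B also uses Voisin's idea of combining two fibrations [Vo2, ACLS].

## 2. Tools

**(T1) Correspondences [CH].** For smooth pure-dimensional $Y_1,Y_2$ projective over $B$, put $\mathrm{Corr}^k_B(Y_1,Y_2)=\mathrm{CH}_{\dim Y_2-k}(Y_1\times_BY_2)$. Composition is defined by refined intersection with the diagonal of the middle factor. Such a correspondence induces, functorially, a morphism of degree $2k$ between the direct images of the constant sheaves. These constructions commute with restriction to open sets, with restriction to fibres of smooth families, and with push-forward to a point when $B$ is projective. For a $B$-morphism $g:Y\to X$ we have $(g\times g)_*a=g_*\,a\,g^*$.

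A correspondence is *supported over* a closed set $S\subset B$ if it is represented by a cycle lying over $S$. By the localization sequence, this is equivalent to vanishing over $B\setminus S$. If $\alpha$ and $\alpha'$ are supported over $S$ and $S'$, then $\alpha\alpha'$ is supported over $S\cap S'$.

**(T2) Nilpotence.** A degree zero self-correspondence of a smooth projective variety is nilpotent if it is algebraically trivial (Voevodsky [Vv], and independently Voisin). On a finite disjoint union of abelian varieties, it is nilpotent if it is homologically trivial (Kimura [Ki, Proposition 7.5]).

**(T3) Semisimplicity [Li, Kl].** Let $A$ be a finite disjoint union of abelian varieties of equal dimension. The endomorphisms of $H^*(A)$ induced by algebraic cycles, of all degrees, form a semisimple algebra containing the Künneth projectors.

**(T4) Spreading [Vo1, §3.1].** In a smooth projective family, a cycle class that vanishes in the Chow group of a very general fibre vanishes over a dense open subset of the base.

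**(T5) Group actions.** Vector fields on a variety lift to its normalization [Se], and then to its functorial resolution [GKK, Corollary 4.7]. For a connected smooth projective $T$, the homomorphism $\mathrm{Aut}^0(T)\to\mathrm{Alb}(T)$ has affine kernel (Nishi–Matsumura [Mt]).

## 3. The intersection form of a fibre

**Lemma 3.1.** *Let $V=\mathbb C^m$ act holomorphically on a projective scheme, and let $Q$ be an equivariant vector bundle on it. Modulo algebraic equivalence, the Chern classes of $Q$ preserve the span of the $V$-stable subvarieties.*

*Proof.* Chern classes are polynomials in Segre classes. These are computed by pulling back to $\mathbb P(Q)$, intersecting with $\mathcal O(1)$, and pushing forward. So it suffices to treat $c_1(L)\cap[S]$, for an equivariant line bundle $L$ on a stable variety $S$. By (T5) we may assume that $S$ is smooth.

Let $G$ be the Zariski closure of the image of $V$ in $\mathrm{Aut}^0(S)$. It is connected and commutative, and it fixes the class of $L$ in $\mathrm{Pic}(S)$. By (T5) and Poincaré reducibility, $\mathrm{Alb}(S)$ has a quotient onto which $G$ maps surjectively with affine kernel. The map from $S$ to this quotient is equivariant, hence smooth. Its Stein factorization is therefore an equivariant smooth map with connected fibres

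$$\phi:S\to A=G/H,$$

where $A$ is an abelian variety and $H$ is affine. Thus $S=G\times^HS_0$, where $S_0=\phi^{-1}(0)$.

The connected affine group $H^0$ acts trivially on $\mathrm{Pic}(S_0)$. Write $L|_{S_0}$ as a difference of very ample bundles, and apply Borel's fixed point theorem to their linear systems. This represents $L|_{S_0}$ by an $H^0$-invariant divisor. Summing its translates under $H/H^0$ gives an $H$-invariant divisor $D_0$ representing $L^k|_{S_0}$, where $k=|H/H^0|$.

Put $D=G\times^HD_0$. The bundle $L^k(-D)$ has $G$-invariant class and is trivial on $S_0$, hence on every fibre of $\phi$. So it equals $\phi^*M$ for a line bundle $M$ on $A$. Since $\phi^*$ is injective on Picard groups, the class of $M$ is translation invariant, that is, $M\in\mathrm{Pic}^0(A)$. Hence $k\,c_1(L)$ is algebraically equivalent to $D$. The components of $D$ are stable because $G$ is connected. ∎

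For the rest of Sections 3 and 4, $f$ is semismall modulo flows. Fix an irreducible closed $Z\subset f(X)$, and write

$$d=\dim Z,\qquad e=e(Z),\qquad r=r(Z),\qquad c=N-d-e=e-r.$$

**Proposition 3.2.** *After replacing $B$ by an open subset meeting $Z$, the variety $Z$ is smooth, and there are a smooth projective morphism $q:Y\to Z$ of pure relative dimension $e$ and a $B$-morphism $g:Y\to X$ with image $f^{-1}(Z)$, with the following properties. Put*

$$\iota=g^*g_*\in\mathrm{Corr}^c_Z(Y,Y).$$

*Then, for every $z\in Z$:*

*(a) a group $V=\mathbb C^m$ acts holomorphically on $Y_z$, and all orbits have dimension at least $r$;*

*(b) $\iota_z$ is algebraically equivalent to a combination $\sum m_j[A_j]$, where each $A_j\subset Y_z\times Y_z$ is an abelian variety of dimension $r$ and a single orbit of the diagonal action.*

We call such data a *chart* for $Z$. A chart may be shrunk further at will.

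*Proof.* The fields of Definition 1.1 are complete, because their trajectories stay in compact fibres. They integrate to a holomorphic action of $V=\mathbb C^m$ over $B$, which preserves each irreducible component of $f^{-1}(Z)$.

Shrink $B$ so that all these components dominate $Z$. Resolve them equivariantly by (T5). Multiply each resolution by a projective space with trivial action, so that its relative dimension becomes $e$. Let $Y$ be the disjoint union of the results. After shrinking again, $Z$ and $q$ are smooth. Statement (a) holds because $g$ is equivariant.

By definition, $\iota$ is the push-forward of the refined intersection $\Delta_X^![Y\times Y]$, which lives on $W=Y\times_XY\subset Y\times_ZY$. Let $C\subset T_X|_W$ be the normal cone of $W$ in $Y\times Y$. Let $\bar C=\mathbb P(C\oplus1)$, with projection $p$ to $Y\times_ZY$. Let $Q$ be the universal quotient bundle, of rank $N$, on $\mathbb P(T_X|_W\oplus1)$. By [Fu, Proposition 3.3 and §6.1],

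$$\iota=p_*\big(c_N(Q)\cap[\bar C]\big).$$

Shrink so that the projective morphism $\bar C\to Z$ is flat. Then $\iota_z=p_*(c_N(Q)\cap[\bar C_z])$. This cycle has dimension $2(d+e)-N-d=r$.

The diagonal action of $V$ preserves $\Delta_X$. It therefore acts on the analytifications of $W$, $\bar C$ and $Q$, preserving the fibres over $Z$. By Lemma 3.1, $\iota_z$ is algebraically equivalent to a combination of stable subvarieties $A_j$ of dimension $r$. The combination is empty if $r<0$.

All orbits in $Y_z\times Y_z$ have dimension at least $r$. The singular locus of $A_j$ is stable and has smaller dimension, so it is empty. Every orbit in $A_j$ is open, so $A_j$ is a single orbit. Being a projective quotient of $V$, it is an abelian variety. ∎

**Lemma 3.3.** *Let $a\in\mathrm{Corr}^{-c}(Y_z,Y_z)$. If $\iota_za$ acts nilpotently on $H^*(Y_z)$, then $\iota_za$ is nilpotent.*

*Proof.* Using the two projections of each $A_j$, write $\sum m_j[A_j]=uv$. Here $v$ is pull-back from $Y_z$ to $\coprod A_j$, and $u$ is a weighted push-forward. Since $uva$ acts nilpotently on cohomology, so does $vau$. By Kimura's theorem $vau$ is nilpotent, and hence so is $uva$. Thus a power of $\iota_za$ is algebraically trivial, and (T2) applies again. ∎

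To construct cycles we also need an algebraic splitting of the factorization through abelian varieties.

**Lemma 3.4.** *There are a finite disjoint union $A$ of $r$-dimensional abelian varieties, a morphism $j:A\to Y_z$, and a degree-preserving algebraic map $s:H^*(A)\to H^*(Y_z)$ such that, on cohomology,*

$$\iota_z=j_*\,(s^t\iota_zs)\,j^*.$$

*Proof.* Call an orbit in $Y_z$ *minimal* if it is a closed subvariety of dimension $r$. Both projections of each abelian variety in Proposition 3.2(b) are minimal orbits.

Let $T$ be a connected component of $Y_z$, and let $G$ be the Zariski closure of the image of $V$ in $\mathrm{Aut}^0(T)$. A minimal orbit $O\subset T$ is an abelian variety of the form $G/K$. We make two observations.

First, $O\to\mathrm{Alb}(T)$ is finite. Indeed, $K$ has a fixed point, so it lies in the affine group $H=\ker(G\to\mathrm{Alb}(T))$. The group $H/K$ is affine and closed in $O$, hence finite. By Poincaré reducibility there is a morphism $\rho:T\to O$ whose restriction $\rho_O$ to $O$ is an isogeny. So the restriction map $H^*(T)\to H^*(O)$ has the algebraic right inverse $(\deg\rho_O)^{-1}\rho^*(\rho_O)_*$.

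Second, the kernel of $H^*(T)\to H^*(O)$ does not depend on $O$. Indeed, $K$ has finitely many components, so $H^1(O)\to H^1(G)$ is injective. Both cohomology rings are exterior algebras on $H^1$, so $H^*(O)\to H^*(G)$ is injective. The kernel in question is therefore the kernel of pull-back along an orbit map $G\to T$. All orbit maps are homotopic, since $T$ is connected.

Choose one minimal orbit in each component that contains one. Let $j:A\to Y_z$ be their union, and let $s$ be the algebraic right inverse of $j^*$ constructed above. By the second observation, $\iota_z$ kills $\ker j^*$. Hence $\iota_z=\iota_zsj^*$. Since $\iota_z$ is its own transpose, we also have $\iota_z=j_*s^t\iota_z$. ∎

## 4. Proof of Theorem A

On a chart, put $\mathcal H=\bigoplus_kR^kq_*\mathbb Q$. For a complex with locally constant cohomology on the smooth variety $Z$, perverse cohomology is ordinary cohomology up to the shift by $d$. In particular, the total perverse cohomology of $Rq_*\mathbb Q$ is $\mathcal H[d]$.

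### Nilpotence

*Proof of Theorem A(1).* We use Noetherian induction on a closed set $S\subset f(X)$ over which $\alpha$ is supported. The case $S=\emptyset$ is trivial.

Let $Z$ be an irreducible component of $S$, and take a chart for $Z$ that misses the other components. Proper surjections are surjective on rational Chow groups. So on the chart we have $\alpha=g_*ag^*$ for some $a\in\mathrm{Corr}^{-c}_Z(Y,Y)$.

Since $\bar\alpha=0$, the correspondence $(\iota a)^2=g^*\alpha g_*a$ acts as zero on $\mathcal H$. By Lemma 3.3, every $\iota_za_z$ is nilpotent. By (T4), some power $(\iota a)^m$ vanishes over an open set $U\subset B$ meeting $Z$. Then $\alpha^{m+1}=g_*a(\iota a)^mg^*$ vanishes over $U$.

By (T1), $\alpha^{m+2}$ is supported over $S\setminus U$, which is strictly smaller than $S$. It is nilpotent by induction. ∎

### The algebra attached to a support

Shrink the chart so that $P^i_Z=\mathcal L^i[d]$ for local systems $\mathcal L^i$, and put $\mathcal L=\bigoplus\mathcal L^i$. Since $\mathcal H[d]$ has strict support $Z$, the maps induced by $g^*$ and $g_*$ on perverse cohomology involve only the summand $P_Z$. We obtain

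$$\bar g^*:\mathcal L\to\mathcal H,\qquad \bar g_*:\mathcal H\to\mathcal L,\qquad \bar g^*\bar g_*=\iota .$$

**Lemma 4.1.** *The map $\bar g^*$ is injective, and $\bar g_*$ is surjective.*

*Proof.* Choose the decomposition in the derived category of mixed Hodge modules [Sa], and let $\kappa:\mathcal L^i[d-i]\to Rf_*\mathbb Q[N]$ be the inclusion of the summand. Put $k=N+i-d$. Then $\kappa_z$ embeds $\mathcal L^i_z$ in $H^k(X_z)$ as a pure Hodge structure of weight $k$, and the stalk of $\bar g^*$ is $g_z^*\kappa_z$.

The kernel of $g_z^*:H^k(X_z)\to H^k(Y_z)$ is $W_{k-1}$, by [De1, Proposition 8.2.5]. This proves injectivity. Surjectivity follows by Verdier duality. ∎

Let $E_z\subset\mathrm{End}(\mathcal L_z)$ consist of the maps $\bar g_*a\bar g^*$, where $a$ runs over the algebraic endomorphisms of $H^*(Y_z)$.

**Lemma 4.2.** *The set $E_z$ is a semisimple subalgebra containing the identity and the projectors onto the $\mathcal L^i_z$. An endomorphism $\varphi$ of $\mathcal L_z$ lies in $E_z$ if and only if $\bar g^*\varphi\bar g_*$ is algebraic.*

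*Proof.* Take $A$ and $s$ from Lemma 3.4, and let $\mathcal A$ be the semisimple algebra of (T3). Put

$$x=s^t\bar g^*,\qquad y=\bar g_*s,\qquad w=xy=s^t\iota_zs\in\mathcal A.$$

By Lemmas 3.4 and 4.1, $\operatorname{rk}w\ge\operatorname{rk}\iota_z=\dim\mathcal L_z$. So $x$ is injective and $y$ is surjective. By semisimplicity there is $w'\in\mathcal A$ with $ww'w=w$. Cancelling $x$ and $y$ gives

$$yw'x=1.$$

If $\varphi=\bar g_*a\bar g^*\in E_z$, then $\bar g^*\varphi\bar g_*=\iota_za\iota_z$ is algebraic. Conversely, if $\bar g^*\varphi\bar g_*$ is algebraic, then $x\varphi y\in\mathcal A$, and

$$\varphi=y\,\big(w'(x\varphi y)w'\big)\,x\in y\mathcal Ax\subset E_z.$$

This proves the criterion, and shows that $E_z=y\mathcal Ax$.

The map $\varphi\mapsto x\varphi yw'$ is an algebra isomorphism from $E_z$ onto $\varepsilon\mathcal A\varepsilon$, where $\varepsilon$ is the idempotent $ww'$. So $E_z$ is semisimple. Finally, $x$ is homogeneous, so the projector onto $\mathcal L^i_z$ equals $yw'\pi x$ for a Künneth projector $\pi$ of $A$. ∎

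**Proposition 4.3.** *Let $\varphi$ be an endomorphism of $P_Z$ of degree $2k$ whose stalks on a chart lie in the algebras $E_z$. Then some $\alpha\in\mathcal C^k$ induces $\varphi$ on $P_Z$ and zero on every other $P_{Z'}$.*

*Proof.* At a very general point $z$, write $\varphi_z=\bar g_*a_z\bar g^*$ with $a_z$ homogeneous. The relative Hilbert scheme of $Y\times_ZY$ has countably many components. Hence $a_z$ belongs to a family of cycles parametrized by an irreducible variety $T$ dominating $Z$. The cohomology classes in this family are locally constant, so the identity $\varphi=\bar g_*a\bar g^*$ holds all over $T$.

Choose a locally closed subvariety of $T$ that is finite étale over a dense open subset of $Z$. Restrict the family to it, push forward, and divide by the degree. After shrinking the chart, this gives a relative cycle $a$ on $Y\times_ZY$ with $\varphi=\bar g_*a\bar g^*$.

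Extend $(g\times g)_*a$ by closure to a class $\alpha\in\mathcal C^k$ over the original base, supported over $Z$. An endomorphism of a perverse sheaf with strict support is determined on a dense open subset of that support. Hence $\bar\alpha=\varphi$ on $P_Z$, and $\bar\alpha=0$ on $P_{Z'}$ whenever $Z'\not\subset Z$.

We finish by induction on $\dim Z$. There are finitely many $Z'\subsetneq Z$ with $P_{Z'}\ne0$. By Lemma 4.2 and the induction hypothesis, the projector onto each such $P_{Z'}$ is induced by some $\varepsilon_{Z'}\in\mathcal C^0$. Replace $\alpha$ by $\alpha(1-\sum\varepsilon_{Z'})$. ∎

### The remaining assertions

*Proof of Theorem A(2).* By Lemma 4.2 and Proposition 4.3, the projectors onto the $P^i_Z$ lie in the image of $\mathcal C^0\to\mathrm{End}(P)$. The kernel is a nil ideal, by (1). Modulo a nil ideal, a complete finite system of orthogonal idempotents lifts, uniquely up to conjugation. ∎

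*Proof of Theorem A(3).* By the projection formula, $\bar g^*\bar\eta\,\bar g_*$ is the composite of $\iota$ with multiplication by $g^*\eta$. So $\bar\eta$ acts on $\mathcal L_z$ through $E_z$.

Let $p^i\in E_z$ be the projector onto $\mathcal L^i_z$, and put $b=\bar\eta^ip^{-i}$. By semisimplicity there is $b'\in E_z$ with $bb'b=b$. Then $p^{-i}b'p^i\in E_z$ is the inverse of $\bar\eta^i:\mathcal L^{-i}_z\to\mathcal L^i_z$, extended by zero. By Proposition 4.3, the inverse of $\eta^i:P_Z^{-i}\to P_Z^i$ is induced by some $\theta\in\mathcal C^{-i}$.

By (1), the two composites of $\pi^i_Z\eta^i\pi^{-i}_Z$ and $\pi^{-i}_Z\theta\pi^i_Z$ differ from the identities of $h_Z^{\pm i}$ by nilpotent elements. So both composites are invertible. ∎

*Proof of Theorem A(4).* We first show that a biholomorphic automorphism $\Phi$ of $X$ over a chart induces on each $\mathcal L_z$ an element $\varphi$ of $E_z$.

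By GAGA, $\Phi_z$ is algebraic. Choose a smooth projective $T$ of pure dimension $e$, a generically finite surjection $p:T\to Y_z$, and a morphism $p':T\to Y_z$ with $gp'=\Phi_zgp$. To find them, resolve a multisection of the fibre product over each component of $Y_z$. With $\kappa$ as in Lemma 4.1, we have $\bar g^*\varphi=g_z^*\Phi_z^*\kappa_z$. Therefore

$$p^*\bar g^*\varphi\bar g_*=p'^*\bar g^*\bar g_*=p'^*\iota_z .$$

The map $p^*$ has an algebraic left inverse, so $\varphi\in E_z$ by Lemma 4.2.

Now apply this to $X\sqcup X'$, which is semismall modulo flows. For each support $Z$, choose a biholomorphism over an open set meeting $Z$. Together with its inverse, it defines an involution of $X\sqcup X'$ over that set. The induced involution of $P_Z$ extends over $B$ by intermediate extension.

By Proposition 4.3, the sum of these involutions is induced by a correspondence of degree zero. Its off-diagonal components induce inverse isomorphisms between the perverse cohomologies of $X$ and $X'$. By (1), they are isomorphisms of relative Chow motives. ∎

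## 5. The standard conjectures

Let $X$ be a projective hyperkähler manifold of dimension $2n$, with symplectic form $\sigma$ and Beauville–Bogomolov form $(\ ,\ )$. Let $h$ act on $H^k(X)$ as $k-2n$, and let $L_x$ denote multiplication by $x\in H^2(X)$. We use the following results.

**(H1)** [LL, Ve1] If $(x,x)\neq0$, there is an $\mathfrak{sl}_2$-triple $(L_x,h,\Lambda_x)$. The assignment $M_x=\frac12(x,x)\Lambda_x$ extends to a linear map on $H^2(X)$. Suppose $\beta,\eta$ are isotropic and $(\beta,\eta)=1$. Then $(L_\eta,h',M_\beta)$ and $(L_\beta,h'',M_\eta)$ are commuting $\mathfrak{sl}_2$-triples, where $h'=[L_\eta,M_\beta]$ and $h''=h-h'$.

**(H2)** [Ms1, Ms2] A Lagrangian fibration on $X$ is equidimensional. Let $\beta$ be its *class*, meaning the pull-back of a very ample class from the base. The fibration extends to every small deformation of $X$ on which $\beta$ stays of type $(1,1)$.

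**(H3)** [Ve2, Hu; Mk, Theorems 2.2 and 3.2] The monodromy group has finite index in $O(H^2(X,\mathbb Z))$. A parallel transport operator $H^2(X_1)\to H^2(X_2)$ that preserves Hodge structures extends to a graded ring isomorphism induced by an analytic cycle on $X_1\times X_2$. Its inverse is induced by the transposed cycle. A hyperkähler manifold with a rational $(1,1)$-class of positive square is projective.

**(H4)** [Kl, Theorem 2.9] The Lefschetz standard conjecture holds for $X$ if there are algebraic isomorphisms $H^{2n+k}(X)\to H^{2n-k}(X)$ for all $k\ge0$.

Fix a Lagrangian fibration $f:X\to B$ with class $\beta$. Subtracting a multiple of $\beta$ from an ample class and rescaling, we obtain an $f$-ample rational class $\eta$ with $(\eta,\eta)=0$ and $(\beta,\eta)=1$.

**Proposition 5.1.** *The operator $M_\beta$ is algebraic.*

*Proof.* Let $F_\bullet$ be the perverse filtration on $H=H^*(X)$, indexed so that $\mathrm{gr}^F_iH=H^*(B,P^i)$. As in [SY], $F_i$ is the sum of the eigenspaces of $h'$ with eigenvalue at most $i$. To see this, write $H\cong\bigoplus H^j(B,P^i)$. By hard Lefschetz for intersection cohomology, the grading by $j$ splits the monodromy filtration of $L_\beta$. So does the grading by $h''$. The claim follows because $i+j$ and $h'+h''$ both equal $h$.

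Grade $\mathrm{End}(H)$ by the eigenvalues of $\operatorname{ad}h'$, which we call weights. An element $\alpha\in\mathcal C^k$ maps $F_i$ into $F_{i+2k}$. So it acts with weights at most $2k$, and its component of weight $2k$ is the action of $\bar\alpha$ on $\mathrm{gr}^FH$.

By Theorem A there are $\mu\in\mathcal C^0$ and $\lambda\in\mathcal C^{-1}$ such that $(\bar\eta,\bar\mu,\bar\lambda)$ is the Lefschetz triple on $P$. Indeed, its lowering operator is a noncommutative polynomial in $\bar\eta$, the degree projectors and the inverse Lefschetz isomorphisms [Kl, §1.4]. The weight $0$ component of $\mu$ is $h'$. The first two members of an $\mathfrak{sl}_2$-triple determine the third, so the weight $-2$ component of $\lambda$ is $M_\beta$.

We now remove the lower-weight terms of $\mu$, in the manner of [De2]. Suppose $\mu$ acts as $h'+u+(\text{lower weights})$, with $u$ of weight $-l<0$. Put $C=\operatorname{ad}M_\beta\circ\operatorname{ad}L_\eta$. The correspondence

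$$\nu=[\lambda,[\eta,\mu]+2\eta]\in\mathcal C^0$$

acts as $Cu+(\text{lower weights})$.

By the representation theory of $\mathfrak{sl}_2$, the operator $C$ is invertible on each negative weight space. So $u=Q(C)Cu$ for some polynomial $Q$. Replacing $\mu$ by $\mu-Q(\operatorname{ad}\lambda\circ\operatorname{ad}\eta)\nu$ removes $u$, and otherwise changes only terms of lower weight.

After finitely many steps, $\mu$ acts as $h'$. The eigenprojectors of $h'$ are then algebraic. Hence so is the weight $-2$ component $M_\beta$ of $\lambda$. ∎

*Proof of Theorem B.* We deform $X$ without changing its motive, until a second fibration class appears.

**Step 1: twists.** We recall the degenerate twistor deformation [Ve3], using Moser's argument. Embed $B$ in a projective space with Fubini–Study form $\omega$, so that $\beta=[f^*\omega]$. On each standard affine chart write $\omega=d\theta_j$, with $\theta_j$ a smooth $(1,0)$-form. Let $U_j\subset B$ be the corresponding Zariski open set.

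Define a smooth $(1,0)$-field $\xi_j$ on $f^{-1}(U_j)$ by $\sigma(\xi_j,\cdot)=f^*\theta_j$. It is a combination of vertical Hamiltonian fields with smooth coefficients. So for $t\in\mathbb C$, the real field $t\xi_j+\overline{t\xi_j}$ has a complete flow commuting with $f$. The Lie derivative of $\sigma$ along this field is $tf^*\omega$, and the flow fixes $f^*\omega$. Its time-one map therefore satisfies

$$\Phi_{j,t}^*\sigma=\sigma+tf^*\omega .$$

The complex structure pulled back by $\Phi_{j,t}$ has $T^{0,1}=\ker(\sigma+tf^*\omega)$, so it does not depend on $j$. This defines a deformation $X_t$ of $X$, with a holomorphic Lagrangian fibration $f:X_t\to B$ of class $\beta$. Over each $U_j$ it is biholomorphic to $X$.

For small $t$, the manifold $X_t$ is hyperkähler with period $\sigma+t\beta$. If it is also projective, then $X_t$ and $X$ have isomorphic Chow motives, by Theorem A(4).

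**Step 2: periods near $\bar\sigma$.** The conjugate manifold $\bar X$ lies in a twistor family of $X$, which identifies their cohomology by parallel transport. It has period $\bar\sigma$ and a Lagrangian fibration of class $-\beta$. By local Torelli and (H2), every period point in $\beta^\perp$ close enough to $\bar\sigma$ belongs to a small deformation of $\bar X$ with a Lagrangian fibration of class $-\beta$.

**Step 3: the choice of $t$.** For a rational class $v\in\langle\beta,\eta\rangle^\perp$, consider the isometry

$$\gamma_v(x)=x+(x,\eta)v-(x,v)\eta-\tfrac12(v,v)(x,\eta)\eta .$$

We have $\gamma_{kv}=\gamma_v^k$. By (H3), $\gamma_{kv}$ is a monodromy operator for all sufficiently divisible $k$.

Suppose $(v,v)\ne0$, and put $t=2(\sigma,v)/(v,v)$. Substitution gives

$$\gamma_v^{-1}(\sigma+t\beta)=\sigma-tv+t\beta=s_v(\sigma)+t\beta,$$

where $s_v$ is the reflection in $v$. This period is orthogonal to $\beta$.

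The class $\operatorname{Im}\sigma$ has positive square and is orthogonal to $\beta$ and $\eta$. The reflection in it sends $\sigma$ to $\bar\sigma$. Choose a rational $v_0\in\langle\beta,\eta\rangle^\perp$ close to $\operatorname{Im}\sigma$, and take $v=kv_0$ with $k$ large and divisible. Then $\gamma=\gamma_v$ is a monodromy operator, $t$ is small, and $\gamma^{-1}(\sigma+t\beta)$ is close to $\bar\sigma$.

Step 2 gives a manifold $X'$ with this period and with a Lagrangian fibration of class $-\beta$. The map $\gamma:H^2(X')\to H^2(X_t)$ is a parallel transport operator preserving Hodge structures.

**Step 4: conclusion.** On $X_t$, the class $x=\beta-\gamma\beta$ has type $(1,1)$, and $(x,x)=(v,v)>0$. So $X_t$ and $X'$ are projective, and the cycle given by (H3) is algebraic.

Proposition 5.1 on $X_t$ shows that $M_\beta$ is algebraic. The same proposition on $X'$, transported by the ring isomorphism of (H3), shows that $M_{\gamma\beta}$ is algebraic on $X_t$. Hence

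$$\Lambda_x=\frac{2}{(x,x)}\,(M_\beta-M_{\gamma\beta})$$

is algebraic on $X_t$. Its powers are isomorphisms $H^{2n+k}(X_t)\to H^{2n-k}(X_t)$. Step 1 transfers them to $X$, and (H4) completes the proof. ∎

*Proof of Corollary C.* Let $a$ be an ample class. By Meyer's theorem there is an integral isotropic divisor class $\ell$, and we may assume $(a,\ell)>0$.

By [AV], the positive cone is cut into chambers by walls $\delta^\perp$, where the $\delta$ are integral $(1,1)$-classes of bounded negative square. The Kähler cone is one chamber. Every chamber is the image of the Kähler cone of some hyperkähler manifold under a parallel transport operator preserving Hodge structures.

Suppose $p=a+s\ell$, with $s\ge0$, lies on a wall $\delta^\perp$. Then $(\delta,\ell)$ is a nonzero integer, since $a$ lies on no wall. Projecting $\delta$ to the plane $\langle a,\ell\rangle$ and using the Hodge index theorem gives

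$$(\delta,\delta)\le-\frac{(p,p)}{(a,\ell)^2}.$$

This bounds $s$. So the ray $a+s\ell$ eventually stays in one chamber, whose closure contains $\ell$.

On the corresponding projective manifold, $\ell$ is nef. By [EM, OAI] it defines a Lagrangian fibration, so Theorem B applies. The conclusion transfers to $X$ by (H3) and (H4). ∎
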